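\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\E{\mathsf{E}}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}

\title{The Bombieri--Lang Conjecture and Sumsets of Powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assuming the Bombieri--Lang conjecture, we prove that a generalized arithmetic progression $H$ of bounded dimension contains $O(|H|^{1/k+\eps})$ perfect $k$th powers, and that a finite set $A$ of squares has additive energy $O(|A|^{2+\eps})$. Both exponents are optimal. The method also improves the sum-product bound for matchings.
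\end{abstract}

\section{Introduction}

Shkredov and Solymosi \cite{SS} studied the additive structure of sets of perfect powers under the Uniformity Conjecture for curves, which follows from the Bombieri--Lang conjecture \cite{CHM}. Their main theorem says that a proper generalized arithmetic progression $H$ of dimension $d$, with sides of comparable length, contains $O(8^d|H|^{\frac34-\frac{3}{32d+4}})$ squares. For $k>3$ they showed that a progression of length $N$ contains at most $N^{1/2}\exp(-c\log^{1/3}N)$ perfect $k$th powers. We apply the Bombieri--Lang conjecture (Conjecture \ref{c:BL} below) to varieties of large dimension, and obtain the right exponent in both problems.

\begin{theorem}\label{t:GAP}
Assume the Bombieri--Lang conjecture. Let $A$ be a set of $k$th powers, $k\ge2$, and let $H$ be a generalized arithmetic progression of dimension $d$. For every $\eps>0$ there is $M=M(k,\eps)$ such that
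\begin{equation}\label{f:GAP}
 |A\cap H|\ll M^d\,|H|^{\frac1k+\eps}\,.
\end{equation}
For squares one has
\begin{equation}\label{f:GAP2}
 |A\cap H|\ll \big(2^d|H|\big)^{\frac12+\eps}\,.
\end{equation}
\end{theorem}

Nothing is required of the sides of $H$, and $H$ need not be proper. The exponent $1/k$ is optimal in every dimension, because $\{1,\dots,L^d\}$ is a proper progression of dimension $d$ with sides of length $L$.

For ordinary progressions Rudin \cite{Ru} conjectured that there are $O(N^{1/2})$ squares among $N$ terms. The best unconditional bound is $O(N^{3/5+\eps})$, due to Bombieri and Zannier \cite{BZ}, following \cite{BGP}. Kravatskiy \cite{Kr} recently deduced Rudin's bound from the $abc$ conjecture, and Croot, Mao and Yip \cite{CMY} have nearly sharp conditional bounds for $k\ge4$. These results concern $d=1$.

In Section \ref{s:energy} we derive \eqref{f:GAP2} from a statement about arbitrary sets of squares. The first estimate below was conjectured by Chang and the second by Ruzsa; see \cite{Ch,CG}.

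\begin{theorem}\label{t:energy}
Assume the Bombieri--Lang conjecture. Let $A$ be a finite set of squares, or of $k$th powers for any $k\ge2$. Then for every $\eps>0$
\[
 \E(A)\ll|A|^{2+\eps}\qquad\text{and}\qquad |A\pm A|\gg|A|^{2-\eps}\,.
\]
\end{theorem}

Under the same conjecture Cilleruelo and Granville \cite{CG} obtained the exponent $11/4$ for the energy of squares. In \cite{SS} it was lowered to $8/3$, and to $5/2$ for cubes, with a further subpolynomial saving. (For $k>3$ the Uniformity Conjecture already gives $\E(A)\ll|A|^2$.) Demeter \cite{De} proved unconditionally that $\E(A)\ll|A|^2\log N$ for subsets of the first $N$ squares. That bound depends on the size of the elements, and ours does not. It is attained by the set of the first $N$ squares, so $\eps$ cannot be dropped from our energy bound.

Our last result concerns a problem of Erd\H{o}s and Szemer\'edi \cite{ESz}. The previous conditional exponents were $4/7$ in \cite{AABL} and $3/5$ in \cite{SS}.

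\begin{theorem}\label{t:matching}
Assume the Bombieri--Lang conjecture. Let $(a_i,b_i)$, $1\le i\le n$, be distinct pairs of integers, and put $S=\{a_i+b_i\}$, $P=\{a_ib_i\}$. Then $|S|+|P|\gg n^{2/3-\eps}$ for every $\eps>0$.
\end{theorem}

All these results are conditional, and the Uniformity Conjecture for curves is not enough for our proofs. A proof of the Bombieri--Lang conjecture was announced by Alp\"oge on 7 December 2026; see \cite[Section 1.4]{Tu}. We do not rely on the announcement. If it is confirmed, our theorems become unconditional.

The difficulty in higher dimension is that a variety of general type may have infinitely many rational points on special subvarieties. However, in a family one exceptional set serves for all fibres, and outside it the number of points in a fibre is bounded. We choose families whose total space is parametrized by variables that can be picked one after another, each in many ways. Most of our configurations then miss the exceptional set, so they are almost determined by their image in the base. The theorems follow by counting.

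\section{Definitions}

The {\it sumset} of $A,B\subset\Q$ is $A+B=\{a+b: a\in A,\ b\in B\}$, and $A-B$ is defined likewise. We write $MA$ for the sumset of $M$ copies of $A$. The {\it additive energy} $\E(A)$ is the number of solutions of $a_1+a_2=a_3+a_4$ in $A$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{f:CS}
 |A|^4\le\E(A)\,|A\pm A|\,.
\end{equation}
A {\it generalized arithmetic progression} of dimension $d$ is a set $H=P_1+\dots+P_d$, where the $P_j$ are finite arithmetic progressions. It is {\it proper} if $|H|=\prod|P_j|$. Since $MP_j$ is covered by $M$ translates of $P_j$, we always have
\begin{equation}\label{f:MH}
 |MH|\le M^d|H|\,.
\end{equation}

By a $k$th power we mean the $k$th power of a rational number, and $k\ge2$ throughout. The constants implied by $\ll$ and $\gg$ may depend on $k$ and $\eps$. They are not effective.

All fields have characteristic zero, and a {\it variety} is quasi-projective and geometrically integral. It is {\it of general type} if it has positive dimension and the canonical class of a smooth projective model is big.

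\section{Preliminaries}

From now on we assume the following conjecture.

\begin{conjecture}[Bombieri--Lang]\label{c:BL}
If $W$ is a variety of general type over a number field $K$, then $W(K)$ is not Zariski dense in $W$.
\end{conjecture}

We combine it with the fibered power theorem \cite[Theorem 0.1]{Ab}.

\begin{theorem}[Abramovich]\label{t:Ab}
Let $\mathcal Y\to S$ be a smooth projective family of complex varieties of general type, with $S$ irreducible. Then for some $n$ the $n$th fibered power $\mathcal Y^n_S$ admits a dominant rational map to a variety of general type.
\end{theorem}

Suppose that the family is defined over $\Q$. The target and the map are defined over a finitely generated field. Dominance and general type are preserved by a general specialization, so we may take them to be defined over a number field. Thus Conjecture \ref{c:BL} implies that
\begin{equation}\label{f:nondense}
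 \mathcal Y^n_S(\Q)\ \text{ is not Zariski dense in }\ \mathcal Y^n_S \,.
\end{equation}

It is well known that a subvariety through a very general point of a variety of general type is again of general type. We include a proof of the form that we need.

\begin{lemma}\label{l:sub}
Let $V$ be a variety of general type over a field $\kappa$, and let $L$ be a finitely generated extension of $\kappa$. If $Y\subset V_L$ is a subvariety of positive dimension and the projection $Y\to V$ is dominant, then $Y$ is of general type.
\end{lemma}

\begin{proof}
We may assume that $V$ is smooth and projective and $Y$ is closed. Let $\widetilde Y\to Y$ be a resolution. Spread it out to a smooth family $\mathcal Y\to S$ with a morphism $g:\mathcal Y\to V$, where $S$ is smooth over $\kappa$ with function field $L$. At the generic point, $dg$ is surjective because $g$ is dominant, and it is injective on $T_{\widetilde Y}$.

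The quotient $T_{\mathcal Y}|_{\widetilde Y}/T_{\widetilde Y}$ is a trivial bundle. Hence it has a trivial subbundle of rank $\dim V-\dim Y$ whose preimage in $T_{\mathcal Y}|_{\widetilde Y}$ maps isomorphically to $g^*T_V$ at the generic point. Taking determinants, we see that $K_{\widetilde Y}-g^*K_V$ is effective on $\widetilde Y$.

A multiple of $K_V$ is the sum of an ample and an effective divisor, both defined over $\kappa$. By dominance, the effective one does not contain $Y$. So $g^*K_V$ is big on $\widetilde Y$, and therefore $K_{\widetilde Y}$ is big.
\end{proof}

The next proposition is a variant of the uniformity theorems of Caporaso, Harris and Mazur \cite{CHM} and of Abramovich and Voloch \cite{AV}, and the use of fibered powers is theirs. We make no assumption about the subvarieties of the fibres.

\begin{proposition}\label{p:unif}
Let $f:X\to B$ be a dominant morphism of varieties over $\Q$ whose generic fibre is a variety of general type. Then there are a proper closed subset $Z\subset X$ and a constant $C$ such that, for every $b\in B(\Q)$, the fibre $f^{-1}(b)$ has at most $C$ rational points outside $Z$.
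\end{proposition}

\begin{proof}
Suppose not. List the proper closed subsets of $X$ defined over $\Q$ as $Z_1,Z_2,\dots$. For each $i$ there are $b_i\in B(\Q)$ and distinct rational points $p_{i,1},\dots,p_{i,i}$ of $f^{-1}(b_i)$ outside $Z_1\cup\dots\cup Z_i$.

Let $F$ be the ultrapower of $\Q$ along a non-principal ultrafilter on $\mathbb N$. By \L{}o\'s's theorem, $\Q$ is algebraically closed in $F$. Moreover, if the rational points of a $\Q$-variety lie in a closed subset defined over $\Q$, then so do its $F$-points. The sequences $(b_i)_i$ and $(p_{i,j})_i$ define a point $b\in B(F)$ and distinct points $p_1,p_2,\ldots\in X(F)$ above $b$. No $p_j$ lies on any $Z_i$, so each $p_j$ maps to the generic point of $X$. Hence $b$ embeds $\kappa=\Q(B)$ into $F$, and $p_j\in V(F)$, where $V$ is the generic fibre of $f$.

Let $Y$ be an irreducible component of positive dimension of the Zariski closure of $\{p_1,p_2,\dots\}$ in $V_F$. Then $Y(F)$ is dense in $Y$, so $Y$ is geometrically integral. It is defined over a finitely generated field $L$ with $\kappa\subset L\subset F$. It dominates $V$, since it contains some $p_j$. By Lemma \ref{l:sub}, it is of general type.

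As $\Q$ is algebraically closed in $L$, we have $L=\Q(S)$ for a smooth variety $S$ over $\Q$. After shrinking $S$, there is a smooth projective family $\mathcal Y\to S$ of varieties of general type whose generic fibre is birational to $Y$ over $L$. By \eqref{f:nondense}, for some $n$ all rational points of $\mathcal Y^n_S$ lie in a proper closed subset $Z'$ defined over $\Q$. The same is then true of all $F$-points.

The inclusion $L\subset F$ gives a point $s\in S(F)$ over the generic point of $S$, so $Z'$ does not contain the fibre of $\mathcal Y^n_S$ over $s$. But this fibre is birational to $Y^n$, and hence its $F$-points are dense. This is a contradiction.
\end{proof}

\begin{corollary}\label{c:unif}
Let $\pi:\A^m\to\A^j$ be a surjective linear map and let $\ell_1,\dots,\ell_e$ be linear forms on $\A^m$, all defined over $\Q$. Suppose that the equations
\[
 \pi(x)=(t_1,\dots,t_j)\,,\qquad z_i^k=\ell_i(x)\quad(1\le i\le e)
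\]
define a variety of general type over $\Q(t_1,\dots,t_j)$. Then there are a non-zero polynomial $R\in\Q[x_1,\dots,x_m]$ and a constant $C$ with the following property. Each fibre of $\pi$ contains at most $C$ points $x\in\Q^m$ such that $R(x)\ne0$ and all $\ell_i(x)$ are $k$th powers.
\end{corollary}

\begin{proof}
The scheme $X$ given by the equations $z_i^k=\ell_i(x)$ is finite and flat over $\A^m$. It is flat over $\A^j$ with geometrically integral generic fibre, so it is a variety. Apply Proposition \ref{p:unif} to $X\to\A^j$, and let $R$ vanish on the image of $Z$ in $\A^m$. Each point $x$ as in the statement lifts to a rational point of $X\setminus Z$.
\end{proof}

To avoid the zeros of $R$ we use the Schwartz--Zippel argument. Call a non-empty set $\mathcal T\subset\Q^m$ {\it $r$-branching} if, for $1\le i\le m$, each initial segment of length $i-1$ of its elements extends to exactly $r$ initial segments of length $i$. In this case $|\mathcal T|=r^m$.

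\begin{lemma}\label{l:SZ}
A non-zero polynomial $R$ of degree $D$ has at most $Dr^{m-1}$ zeros in an $r$-branching set $\mathcal T\subset\Q^m$.
\end{lemma}

\begin{proof}
The case $m=1$ is clear. For $m>1$, let $R_0x_m^e$ be the leading term of $R$ in $x_m$. By induction, $R_0$ vanishes on at most $(D-e)r^{m-2}$ initial segments of length $m-1$, and each of these has $r$ extensions. Any other segment extends to at most $e$ zeros of $R$.
\end{proof}

\section{The energy of squares}\label{s:energy}

We need two geometric lemmas. The first one recognizes varieties of general type among covers branched along hyperplanes, which need not be in general position.

\begin{lemma}\label{l:criterion}
Let $\ell_0=1,\ell_1,\dots,\ell_{2n+2}$ be polynomials of degree at most one in $u_1,\dots,u_n$ over an algebraically closed field. Suppose that, for $1\le\rho\le n$, each $\rho$-dimensional space of such polynomials contains $\ell_i$ for at most $2\rho-1$ indices $i\ge0$. Then the equations $z_i^k=\ell_i(u)$, $1\le i\le 2n+2$, define a variety of general type.
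\end{lemma}

\begin{proof}
The case $\rho=1$ shows that $\ell_1,\dots,\ell_{2n+2}$ define distinct hyperplanes, so the cover is integral by Kummer theory. The case $\rho=n$ shows that the $\ell_i$ span the space of all polynomials of degree at most one. For $g$ in this space put
\[
 \omega_g=\frac{g\cdot(du)^{\otimes2}}{\ell_1\cdots\ell_{2n+2}}\,,\qquad du=du_1\wedge\dots\wedge du_n\,.
\]
It is enough to show that $\omega_g$ is regular on a smooth projective model of the cover. Indeed, the ratios $\omega_{u_i}/\omega_1=u_i$ then show that the bicanonical map is generically finite.

Let $v$ be the order of vanishing along a prime divisor of the model. Every $v(\ell_i)$ is a multiple of $k$. Put $\mu=\min_{i\ge0}v(\ell_i)$, so that $v(g)\ge\mu$. If all $v(\ell_i)$ are zero, then $g$ and the $u_i$ are regular along the divisor, and so is $\omega_g$.

Otherwise the $v(\ell_i)$ are not all equal, since $v(\ell_0)=0$. For $t\ge1$ let
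\[
 F_t=\{i: v(\ell_i)\ge\mu+t\}\,,\qquad \rho_t=\dim\operatorname{span}\{\ell_i:i\in F_t\}\,.
\]
This span contains no function of order $\mu$, so $\rho_t\le n$. Thus $2\rho_t-|F_t|\ge1$ whenever $F_t\neq\emptyset$. As $k\ge2$, we have $F_2=F_1\ne\emptyset$, and therefore
\begin{equation}\label{f:flats}
 \sum_{t\ge1}(2\rho_t-|F_t|)\ge2\,.
\end{equation}

Choose among the $\ell_i$ a basis $\lambda_0,\dots,\lambda_n$ that contains a basis of each of these nested spans. Then $\sum_s v(\lambda_s)=(n+1)\mu+\sum_t\rho_t$. By the formula for the Jacobian of a projective transformation,
\[
 du=c\,\lambda_0\lambda_1\cdots\lambda_n\cdot d\log\frac{\lambda_1}{\lambda_0}\wedge\dots\wedge d\log\frac{\lambda_n}{\lambda_0}
\]
with a constant $c\ne0$. A wedge product of logarithmic differentials has at most a simple pole along a prime divisor. Hence
\[
 v(du)\ge(n+1)\mu+\sum_t\rho_t-1\,.
\]
Also $v(\ell_0\ell_1\cdots\ell_{2n+2})=(2n+3)\mu+\sum_t|F_t|$. The terms with $\mu$ cancel, and \eqref{f:flats} gives
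\[
 v(\omega_g)\ge\sum_t(2\rho_t-|F_t|)-2\ge0\,. \qedhere
\]
\end{proof}

The second lemma describes a long chain of additive quadruples with fixed ends.

\begin{lemma}\label{l:chain}
Let $m\ge8$, and put $y_j=x_{j-1}-x_j+x_{j+1}$ for $2\le j\le m-1$. The hypothesis of Corollary \ref{c:unif} holds for
\[
 \pi(x)=(x_1,x_2,x_{m-1},x_m)
\]
and the forms $x_3,\dots,x_{m-2},\,y_2,\dots,y_{m-1}$.
\end{lemma}

\begin{proof}
We work over the algebraic closure of $\Q(x_1,x_2,x_{m-1},x_m)$. Call the indices $3,\dots,m-2$ {\it inner}. There are $n=m-4$ inner variables and $n+2$ functions $y_j$. So we have $2n+2$ functions in all, and we may check the condition of Lemma \ref{l:criterion}.

First we show that every proper subfamily of the $y_j$ is linearly independent. Suppose that $\sum_jc_jy_j=0$ and some $c_j$ is zero. The coefficients of the inner variables give $c_{i-1}-c_i+c_{i+1}=0$ for $3\le i\le m-2$. Two consecutive terms determine a solution of this recurrence. Since one term vanishes, after scaling we may assume that all $c_j$ are integers. The constant term of the relation is
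\[
 c_2x_1+(c_3-c_2)x_2+(c_{m-2}-c_{m-1})x_{m-1}+c_{m-1}x_m=0\,.
\]
This forces $c_2=c_3=0$, and so all $c_j$ vanish.

Now let $\Lambda$ be a space of dimension $\rho$, where $1\le\rho\le n$. Let $I$ be the set of inner $i$ with $x_i\in\Lambda$, and let $J=\{j:y_j\in\Lambda\}$. By the previous paragraph $|J|\le\rho$. Also $\Lambda$ contains at most $\rho$ members of the basis $1,x_3,\dots,x_{m-2}$. It remains to exclude equality in both counts.

In that case $\Lambda$ is spanned by members of the basis. So for $j\in J$ it contains each member that occurs in $y_j$. Note that $1$ occurs in $y_j$ exactly when $j\in\{2,3,m-2,m-1\}$.

If $1\notin\Lambda$, then $J\subset[4,m-3]$, and $I$ contains $J$, $\min J-1$ and $\max J+1$. This gives $\rho=|I|\ge\rho+2$, which is impossible.

If $1\in\Lambda$, then $|I|=\rho-1<n$, so some inner index $i$ is not in $I$. Then $i-1,i,i+1\notin J$. Send $j\in J$ to $j+1$ if $j<i$, and to $j-1$ if $j>i$. This is an injection of $J$ into $I$, which contradicts $|J|=\rho$.
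\end{proof}

The main result of this section is best stated for graphs. For a finite graph $G$, let $W_2(G)=\sum_w\deg(w)^2$ be the number of walks $(w_0,w_1,w_2)$. Let $W_4(G)$ be the number of closed walks $(w_0,w_1,w_2,w_3)$ of length four. Vertices may repeat.

\begin{theorem}\label{t:C4}
Let $A$ be a finite set of $k$th powers. Let $G$ be a bipartite graph whose classes are (disjoint copies of) finite sets $U,V\subset\Q$. Suppose that $u-v\in A$ whenever $u\in U$ and $v\in V$ are adjacent. Then for every $\eps>0$
\[
 W_4(G)\ll|A|^{\eps}\,W_2(G)\,.
\]
\end{theorem}

\begin{proof}
Fix $m\ge8$ with $4/m\le\eps$. Lemma \ref{l:chain} and Corollary \ref{c:unif} provide a polynomial $R$, of degree $D$ say, and a constant $C$. They depend only on $k$ and $m$. We may assume that $G$ has an edge. Put
\[
 r=\left\lfloor \frac{W_4(G)}{4W_2(G)}\right\rfloor .
\]
We must show that $r\ll|A|^\eps$, so we may assume that $r>2D$.

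Start with the family of all closed walks of length four. If a walk $(w_0,w_1,w_2)$ is the beginning of at least one but fewer than $r$ members, delete these members and their cyclic shifts. Repeat this as long as possible. No walk $(w_0,w_1,w_2)$ is treated twice, so at most $4(r-1)W_2(G)<W_4(G)$ members are deleted. We are left with a non-empty family $\mathcal F$ that is closed under cyclic shifts.

Call $(w_0,w_1,w_2)$ {\it good} if it is the beginning of a member of $\mathcal F$. For each good walk fix exactly $r$ vertices $w_3$ with $(w_0,w_1,w_2,w_3)\in\mathcal F$, and call them its successors. For any successor $w_3$, the walk $(w_1,w_2,w_3)$ is again good.

Fix a good walk $(w_{-2},w_{-1},w_0)$. For $j=1,\dots,m$ in turn, let $w_j$ be any successor of $(w_{j-3},w_{j-2},w_{j-1})$. Then $w_j$ is adjacent to $w_{j-1}$ and to $w_{j-3}$. Put $\sigma_j=1$ if $w_j\in U$ and $\sigma_j=-1$ if $w_j\in V$, and set $x_j=\sigma_j(w_j-w_{j-1})$. Then $x_j\in A$. Since the signs alternate, we also have
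\[
 y_j=x_{j-1}-x_j+x_{j+1}=\sigma_{j+1}(w_{j+1}-w_{j-2})\in A\qquad(2\le j\le m-1)\,.
\]

The sequences $(x_1,\dots,x_m)$ obtained in this way form an $r$-branching set. By Lemma \ref{l:SZ}, at least $r^m/2$ of them satisfy $R(x)\ne0$. On the other hand, $(x_1,x_2,x_{m-1},x_m)$ takes at most $|A|^4$ values. By Corollary \ref{c:unif}, each value comes from at most $C$ sequences with $R(x)\neq0$. Hence $r^m\le2C|A|^4$, and $r\ll|A|^{\eps}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:energy} and of \eqref{f:GAP2}]
After multiplying by a $k$th power, we may assume that $A\subset\Z\cap[-T,T]$. Take $U=V=\{1,\dots,L\}$, and join $u$ to $v$ when $u-v\in A$. Then $W_2(G)\le2L|A|^2$. Each solution of $a_1-a_2+a_3=a_4$ in $A$ and each $u\in U$ with $3T<u\le L-3T$ give a closed walk
\[
 (u,\ u-a_1,\ u-a_1+a_2,\ u-a_1+a_2-a_3)\,.
\]
These walks are distinct, so Theorem \ref{t:C4} yields $(L-6T)\E(A)\ll L|A|^{2+\eps}$. Letting $L\to\infty$, we get the energy bound. The bound for $|A\pm A|$ follows from \eqref{f:CS}.

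Applying it to $A\cap H$ and using \eqref{f:MH}, we obtain
\[
 |A\cap H|^{2-\eps}\ll|H+H|\le2^d|H|\,.
\]
As $\eps$ is arbitrary, this proves \eqref{f:GAP2}.
\end{proof}

\section{Pairs with a square sum}

For $5\le|U|\le|V|$ it is shown in \cite{SS} that $O(|U||V|^{4/5}+|V|)$ pairs in $U\times V$ add up to a square. When $U=V=\{1,\dots,N\}$ there are $\gg N^{3/2}$ such pairs. Thus the exponent in the next theorem is optimal for squares and sets of equal size.

\begin{theorem}\label{t:pairs}
Let $U,V\subset\Q$ be finite sets with $|U|\le|V|$. For every $\eps>0$, the number of pairs $(u,v)\in U\times V$ such that $u+v$ is a $k$th power is $O(|U|^{1/2+\eps}|V|)$.
\end{theorem}

\begin{proof}
By cutting $V$ into pieces of size at most $|U|$, it suffices to prove the bound $O(N^{3/2+\eps})$ when $|U|,|V|\le N$. Let $G$ be the graph on $U$ and $-V$ formed by these pairs, and let $e$ be their number. At most $N^2$ powers occur as sums.

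There are at most $2N^2$ ordered pairs of vertices from the same class. Their codegrees add up to $W_2(G)$, and the squares of their codegrees add up to $W_4(G)$. By the Cauchy--Schwarz inequality and Theorem \ref{t:C4},
\[
 W_2(G)^2\le2N^2W_4(G)\ll N^{2+2\eps}\,W_2(G)\,.
\]
Hence $(2e)^2\le2N\,W_2(G)\ll N^{3+2\eps}$.
\end{proof}

\section{Higher powers}

The energy cannot give an exponent below $1/2$ in Theorem \ref{t:GAP}, so we pass to longer sums. The set to which we apply Lemma \ref{l:SZ} is now simply a Cartesian power of $A$.

\begin{theorem}\label{t:MA}
For every $k\ge2$ and $\eps>0$ there is an integer $M$ such that any finite set $A$ of $k$th powers satisfies
\[
 |MA|\gg|A|^{k-\eps}\,.
\]
\end{theorem}

\begin{proof}
Fix $j\ge3$ with $2/j\le\eps$, and put $m=jk-2$, so that $m>j$. Define $\pi:\A^m\to\A^j$ by
\[
 \pi_l(x)=\sum_{i=1}^m i^{\,l-1}x_i\qquad(1\le l\le j)\,,
\]
and take the forms $\ell_i=x_i$. The equations of Corollary \ref{c:unif} define the part $z_0\ne0$ of
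\begin{equation}\label{f:CI}
 \sum_{i=1}^m i^{\,l-1}z_i^k=t_lz_0^k\qquad(1\le l\le j)
\end{equation}
in $\mathbb P^m$.

The coefficient matrix of \eqref{f:CI} consists of Vandermonde columns and one generic column, so any $j$ of its columns are independent. Hence every point of \eqref{f:CI} has at least $j+1$ non-zero coordinates, and the Jacobian matrix has rank $j$ there. Thus \eqref{f:CI} is a smooth complete intersection of dimension $m-j\ge1$, and in particular it is geometrically integral. By adjunction, its canonical bundle is $\mathcal O(jk-m-1)=\mathcal O(1)$. So it is of general type.

Let $R$ and $C$ be given by Corollary \ref{c:unif}. We may assume that $|A|\ge2\deg R$. By Lemma \ref{l:SZ}, $R$ is non-zero on at least half of $A^m$. With $M=\sum_{i\le m}i^{\,j-1}$, each $\pi_l$ takes at most $|MA|$ values on $A^m$. Therefore
\[
 \tfrac12|A|^{jk-2}\le C\,|\pi(A^m)|\le C\,|MA|^j\,,
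\]
that is, $|MA|\gg|A|^{k-2/j}$.
\end{proof}

\begin{proof}[Proof of \eqref{f:GAP}]
Choose $0<\delta<1$ with $1/(k-\delta)\le1/k+\eps$. Theorem \ref{t:MA}, applied to $A\cap H$, and inequality \eqref{f:MH} give
\[
 |A\cap H|^{k-\delta}\ll|MH|\le M^d|H|\,.
\]
This completes the proof of Theorem \ref{t:GAP}.
\end{proof}

If $H$ is any finite set with $|H+H|\le K|H|$, then $|MH|\le K^M|H|$ by the Pl\"unnecke--Ruzsa inequality \cite{TV}. The same argument then gives $|A\cap H|\ll K^M|H|^{1/k+\eps}$.

\section{Sums and products along a matching}

We use the reduction to squares from \cite{AABL,SS}.

\begin{proof}[Proof of Theorem \ref{t:matching}]
Put $U=\{s^2:s\in S\}$ and $V=\{-4p:p\in P\}$. For each $i$, the numbers $(a_i+b_i)^2\in U$ and $-4a_ib_i\in V$ add up to the square $(a_i-b_i)^2$. They determine $(a_i,b_i)$ up to order and a common sign. So at least $n/4$ pairs in $U\times V$ have a square sum, and Theorem \ref{t:pairs} gives $n\ll(|S|+|P|)^{3/2+\eps}$.
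\end{proof}

A construction of Alon, Ruzsa and Solymosi \cite{ARS} gives examples with $|S|+|P|\ll n^{4/5+\eps}$. We do not know where between $2/3$ and $4/5$ the true exponent lies.

We end with a problem that our method does not settle. Let $f$ be a trigonometric polynomial with frequencies in a finite set $A$ of integer squares. Splitting its coefficients into dyadic ranges, one obtains $\|f\|_4\ll|A|^\eps\|f\|_2$ from Theorem \ref{t:energy}. Rudin \cite{Ru} asked whether $\|f\|_p\le C_p\|f\|_2$ for $p<4$, with no loss in $|A|$. Our argument always leaves a factor such as $|A|^{4/m}$, which comes from the ends of the chain.

\bigskip

{\bf Question.} Does the Bombieri--Lang conjecture imply that the squares form a $\Lambda(p)$ set for all $p<4$?

\end{document}
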